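# Stability and Endoscopy for Galois Periods

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a quadratic extension of number fields and $G_0$ a split reductive $F$-group. We stabilize the spectral side of the relative trace formula for Galois periods of $G_0(\mathbb A_E)$, on cusp forms that are regular unitary principal series at finitely many non-split places. The period has finitely many components. Their squared norms are stable distributions, and their cross terms are endoscopic transfers. For symplectic and odd orthogonal groups it follows that distinction survives any change within tempered $L$-packets at split places. We also obtain cases of functoriality that need no discrete series component. For example, under the regularity condition, cusp forms on $\mathrm{PGL}_8$ transfer weakly to cusp forms on $E_7$ after a quadratic base change.

## Introduction

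### 0.1 Motivation

Let $H$ be a connected reductive $F$-group and $G=\mathrm{Res}_{E/F}H_E$. A cuspidal representation of $G(\mathbb A)$ is *$H$-distinguished* if the Galois period $\int_{[H]}\varphi$ is non-zero on it. Mahendraker [Ma] asks for a relative version of the theorem of Labesse and Langlands [LL]. If finitely many local components of a distinguished representation are replaced by distinguished members of their $L$-packets, is the result automorphic and distinguished? He proposes to decide this by stabilizing the relative trace formula (RTF) of $G/H$. He computes its geometric side for $\mathrm{SL}_2$ and announces a stabilization in that case with Leslie.

For $\mathrm{SL}_n$ much is known by restriction from $\mathrm{GL}_n$ [AP, AM]. Leslie [Le] constructed endoscopic symmetric varieties and pre-stabilized the regular elliptic terms of many relative trace formulae. Lapid and Rogawski [LR] stabilized unitary periods of Eisenstein series on $\mathrm{GL}_3$, and unitary periods on $\mathrm{GL}_n$ are treated in [FLO]. Prasad's conjectures [P] suggest that a Galois period should in general be a sum over a fiber of base change. I know of no spectral stabilization for general groups.

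### 0.2 What is Proved?

Part 1 constructs an RTF that needs no truncation and proves the stability theorem. Part 2 identifies the unstable terms. Part 3 applies this to functoriality.

The method rests on a difference between the RTF and the usual trace formula. At a non-split place, points far out on the split torus of the symmetric space have *anisotropic* stabilizers, and the relative characters of regular principal series do not vanish there. Elliptic test functions can therefore detect principal series.

Let $G_0$ be a split connected reductive $F$-group, with split maximal torus $A$, Weyl group $W$ and Chevalley involution $C$. Put
$$G=\mathrm{Res}_{E/F}G_{0,E},\qquad g^*=C(\bar g)^{-1},\qquad X=\{x\in G:x^*=x\},\qquad g\cdot x=gxg^*.$$
For $x\in X(F)$ with stabilizer $H_x$, the pair $(G,H_x)$ is a Galois symmetric pair. One of the $H_x$ is quasi-split. It is $G_0$ itself when $-1\in W$, as for $\mathrm{SL}_2$, $\mathrm{Sp}_{2n}$, $\mathrm{SO}_{2n+1}$, $G_2$, $F_4$, $E_7$ and $E_8$. For $\mathrm{GL}_n$ it is a unitary group.

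For $\Phi\in C_c^\infty(X(\mathbb A))$, let $\mathscr P_\Pi(\Phi)$ be the projection of its theta series to a cuspidal representation $\Pi$. Then $\mathscr P_\Pi\ne0$ exactly when $\Pi$ is distinguished by some $H_x$.

Let $v$ be a finite non-split place. A character $\chi_v$ of $A(E_v)$ is *regular* if it is unitary, Galois invariant and fixed by no non-trivial element of $W$. The principal series $I(\chi_v)$ is then irreducible. A *lift* of $\chi_v$ is a character $\xi_v$ of $A(F_v)$ with $\xi_v\circ N=\chi_v$, where $N$ is the norm. Any two lifts differ by $\eta^\kappa=\eta\circ\kappa$, where $\eta$ is the quadratic character of $E/F$ and $\kappa\in X^*(A)/2=\widehat A[2]$.

Fix a non-empty finite set $S_0$ of such places and regular characters $\chi=(\chi_v)_{v\in S_0}$. We say $\Pi$ has *type $\chi$* if $\Pi_v\simeq I(\chi_v)$ for all $v\in S_0$. In §3 we attach to each lift $\xi=(\xi_v)$ a component
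$$\mathscr P_{\Pi,\xi}:C_c^\infty(X(\mathbb A^{S_0}))\to\Pi^{S_0}.$$
The period vanishes if and only if all its components do. Define the relative characters
$$J_\Pi^{\xi,\xi'}(\Phi_1\otimes\overline{\Phi_2})=\langle\mathscr P_{\Pi,\xi}\Phi_1,\mathscr P_{\Pi,\xi'}\Phi_2\rangle .$$
Sums over $\Pi$ always run over an orthogonal decomposition, so they count multiplicities.

### 0.3 Stability

A distribution is *stable* if it vanishes on every function whose stable orbital integrals (§2.3) vanish.

**Theorem A.** *Let $S$ be a finite set of places outside $S_0$, each finite or split. Fix a lift $\xi$, an infinitesimal character, an irreducible representation $\tau$ of $G(\mathbb A^{S\cup S_0})$, and a test function $\Psi^S$ outside $S\cup S_0$. Then*
$$\Psi_S\longmapsto\sum_\Pi J_\Pi^{\xi,\xi}(\Psi_S\otimes\Psi^S)$$
*is stable. The sum is over cuspidal $\Pi$ of type $\chi$ with the given infinitesimal character and $\Pi^{S\cup S_0}\simeq\tau$.*

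At a split place a distinguished representation has the form $\sigma\boxtimes(\sigma^\vee\circ C)$. Theorem A says there that $\sum_\sigma p_\xi(\sigma)\operatorname{tr}\sigma$ is stable, where $p_\xi(\sigma)\geq 0$ is the squared norm of the $\xi$-component of the period. This is the relative multiplicity formula at split places, and no sign condition appears in it.

**Corollary A.** *Let $G_0=\mathrm{Sp}_{2n}$ or $\mathrm{SO}_{2n+1}$. Let $\Pi$ be an $H_x$-distinguished cuspidal representation of type $\chi$ with generic Arthur parameter. At finitely many split places where the parameter is bounded, replace $\sigma_v$ by any member of its $L$-packet. The resulting representation is cuspidal automorphic and $H_x$-distinguished.*

### 0.4 The Endoscopic Terms

For the remaining results we make the following assumption. Here $S_{\rm bad}$ is a finite set of places depending only on $F$ and $G_0$.

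> $(\star)$ The group $G_0$ has connected center and simply connected derived group. The archimedean places split in $E$. The set $S_0$ contains every non-split place that ramifies in $E$ or lies in $S_{\rm bad}$.

Every split adjoint group is the adjoint group of such a $G_0$. Let $\kappa\in\widehat A[2]$, and let $G_{0,\mathfrak e}$ be the split group dual to the centralizer of $\kappa$ in $\widehat G_0$. We assume that it has the same semisimple rank as $G_0$. It gives rise to $G_{\mathfrak e}$ and $X_{\mathfrak e}$ as above.

Let $S$ be a finite set of split places containing the archimedean ones. Write $c(\Pi)$ for the infinitesimal character of $\Pi$ together with its Satake parameters at the split places outside $S$. A test function is *basic* at $v$ if it is the indicator function of the integral points there.

**Theorem B.** *Assume $(\star)$. There is $\mu\in X^*(A)$, and for each lift $\xi$ a constant $C_\xi\neq0$, with the following property. Let $\Psi$ and $\Psi_{\mathfrak e}$ be test functions outside $S_0$ that match at $S$ in the sense of Langlands–Shelstad and are basic elsewhere. Then for every $c$,*
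$$\sum_{c(\Pi)=c}J_\Pi^{\xi\eta^\mu,\;\xi\eta^{\mu+\kappa}}(\Psi)=C_\xi\sum_{c(\Pi_{\mathfrak e})\mapsto c}J_{\Pi_{\mathfrak e}}^{\xi,\xi}(\Psi_{\mathfrak e}).$$
*Both sums are finite and run over cuspidal representations of type $\chi$.*

In particular, if the left side is non-zero, then $c$ comes from a distinguished cusp form on $G_{\mathfrak e}$.

### 0.5 Functoriality

In the usual stable trace formula, contributions from different endoscopic groups might cancel. This is commonly prevented by a discrete series hypothesis; see [Ga, §7.4] for a discussion. In Theorem B the places of $S_0$ separate the endoscopic groups, and the right side is of positive type.

**Theorem C.** *Assume $(\star)$. Let $\Pi_{\mathfrak e}$ be a cuspidal representation of $G_{\mathfrak e}(\mathbb A)$ of type $\chi$ that is generic at each split place. Suppose $\mathscr P_{\Pi_{\mathfrak e}}$ is non-zero on a function that is basic at the non-split places outside $S_0$. Then there is a distinguished cuspidal representation $\Pi$ of $G(\mathbb A)$ of type $\chi$ such that $\Pi_v$ is the unramified transfer of $\Pi_{\mathfrak e,v}$*

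1. *at almost all split places, and*
2. *at almost all inert places where $\Pi_{\mathfrak e,v}$ is induced from a character regular for $G_0$.*

The places in (1) have density one among the places of $E$.

**Corollary C.** *Let $(G_{\rm ad},G_1)$ be one of the split pairs*
$$(E_7,\ \mathrm{PGL}_8),\qquad(E_6,\ \mathrm{PGL}_2\times\mathrm{PGL}_6),\qquad(G_2,\ \mathrm{PGL}_2\times\mathrm{PGL}_2),$$
*and let $E/F$ and $S_0$ satisfy $(\star)$. Let $\pi$ be a cuspidal representation of $G_1(\mathbb A)$ that is unramified at the non-split places outside $S_0$. For $v\in S_0$, suppose that $\pi_v$ is a unitary principal series whose inducing character pulls back, through the norm, to a regular character of $A(E_v)$. Then the base change $\pi_E$ transfers, in the sense of Theorem C, to a cuspidal representation of $G_{\rm ad}(\mathbb A_E)$.*

For a Hecke–Maass cusp form on $\mathrm{SL}_8(\mathbb Z)$ and a real quadratic field $E$, the only hypothesis is that finitely many Satake parameters be tempered and avoid a proper closed subvariety.

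*Remark.* We do not stabilize the RTF for all test functions, and we say nothing about representations with no regular place. At non-split places Theorem A gives stability, but translating it into a statement about $L$-packets would need local character identities that are not proved here. Only Corollary A uses Arthur's classification.

# Part 1. The RTF at a Non-split Place

## 1. Basic Notation and Conventions

Fix a pinning of $G_0$ over $\mathbb Z$, with roots $R$, half-sum $\rho$ of the positive roots, and homomorphisms $\iota_i:\mathrm{SL}_2\to G_0$ for the simple roots $\alpha_i$. The involution $C$ inverts $A$ and satisfies $C\circ\iota_i=\iota_i\circ\mathrm{Ad}\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$.

Put $T=\mathrm{Res}_{E/F}A_E$ and $T^1=\ker(N:T\to A)$. Then $X\cap T=A$ and $t\cdot a=N(t)a$. Let $B=TU$ and $\bar B=T\bar U$ be the standard and opposite Borel subgroups of $G$, so that $U^*=\bar U$. Induction and the Jacquet functors $r_U$ are normalized. We write $\mathcal S$ for $C_c^\infty$.

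Let $A^\infty$ be the usual central vector subgroup of $G(\mathbb A)$, and put $[G]=A^\infty G(F)\backslash G(\mathbb A)$. Automorphic representations are trivial on $A^\infty$. Tori carry Tamagawa measures. At finite places, $G(\mathcal O_v)$ and $X(\mathcal O_v)$ have volume one.

A *test function* $\Psi$ on $X\times X$ is a finite sum of tensors $\Phi_1\otimes\overline{\Phi_2}$. At a split place $X(F_v)=G_0(F_v)$, and all our distributions depend only on
$$f(\gamma)=\int\Psi(\gamma x,x)\,dx.$$
Every $f\in\mathcal S(G_0(F_v))$ arises, by Dixmier–Malliavin. The orbital integrals of $\Psi$ are those of $f$. The map $\mathcal S(X(F_v))\to\sigma\boxtimes(\sigma^\vee\circ C)$ is unique up to a scalar, and its relative character is $\operatorname{tr}\sigma(f)$.

At split archimedean places we take $f$ to be $K_\infty$-finite. At the other archimedean places we take $\Phi_1=h\star\Phi$ with $h$ a $K_\infty$-finite function on $G(F_v)$. Arthur's multipliers [A83] then act on test functions.

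## 2. The Symmetric Space and its Geometric Data

### 2.1 Rational and Adelic Orbits

Put $H=H_1$, so that $X=G/H$. The Galois group $\Gamma$ acts on $Z(\widehat H_x)$ and $Z(\widehat G)$ through $\mathrm{Gal}(E/F)$. Kottwitz's duality [K84, §4] and Chebotarev's theorem give
$$\ker^1(F,H_x)=\ker^1(F,G)=1.\tag{1}$$
Hence distinct $G(F)$-orbits in $X(F)$ lie in distinct $G(\mathbb A)$-orbits. Define
$$\Theta_\Phi(g)=\int_{A^\infty}\sum_{x\in X(F)}\Phi((zg)^{-1}\cdot x)\,dz .$$
Unfolding shows that $\mathscr P_\Pi$ is non-zero on $\mathcal S(G(\mathbb A)\cdot x)$ exactly when $\Pi$ is $H_x$-distinguished.

For $x\in X(F_v)$, let $\omega_v(x)=\pm1$ be the Kottwitz pairing of its class in $H^1(F_v,H)$ with the central element $(2\rho)(-1)$ of $\widehat H$. This is the Kottwitz sign of $H_x$ relative to $H$. It is trivial at split places, and on $X(\mathcal O_v)$ when $v$ is unramified in $E$. It satisfies the product formula on $X(F)$ [K86, §2]. For $a\in A(F_v)$ we have $\omega_v(a)=\eta^{2\rho}(a)$.

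### 2.2 Geometric Data

Put $\mathfrak c=A/W$. For $y=(x_1,x_2)\in X\times X$, the invariants of $\gamma=x_1x_2^{-1}$ are Galois fixed. This defines a $G$-invariant map $X\times X\to\mathfrak c$, with fibers $Y_{\mathfrak o}$. For fixed $x_2$, the map $x_1\mapsto\gamma$ identifies $X(F)$ with the elements of $H_{x_2}(E)$ inverted by Galois conjugation.

Call $\mathfrak o$ *regular* if its preimages in $A$ have centralizer $A$. Then $Y_{\mathfrak o}$ is one geometric orbit. Its stabilizer $T_{\mathfrak o}$ is the twist of $T^1$ by the $W$-torsor above $\mathfrak o$.

**Lemma 2.1.**

1. *Suppose $G_0$ has simply connected derived group, and is semisimple or has connected center. Then $X\times X\to\mathfrak c$ has a section $y_0$ along which $\gamma$ is a regular element.*
2. *For every $G_0$, some $H_x$ is quasi-split, and $Y_{\mathfrak o}$ has a rational point for every regular $\mathfrak o$ over $F$ or $F_v$.*

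*Proof.* (1) Split the simple roots into two sets $I_\pm$, each consisting of pairwise orthogonal roots. The elements $y_i(t)=\iota_i\left(\begin{smallmatrix}t&1\\-1&0\end{smallmatrix}\right)$ lie in $X$. Choose a torus $A_1\subset A$ complementary to $A\cap G_{0,\rm der}$. If the center is connected, the simple roots are part of a basis of $X^*(A)$. So in either case we can write $s\in A_1$ algebraically as $s_+s_-$, with $\alpha_i(s_\pm)=1$ for $i\in I_\pm$. Put
$$x_1=s_+\prod_{i\in I_+}y_i(t_i),\qquad x_2^{-1}=s_-\prod_{i\in I_-}y_i(t_i).$$
The factors in each product commute, so $x_1,x_2\in X$. For fixed $s$, the elements $x_1x_2^{-1}$ form a central translate of a Steinberg section [St, Theorem 1.4]. Thus they are regular, and $(s,(t_i))\mapsto\mathfrak o$ is an isomorphism onto $\mathfrak c$.

(2) Apply (1) to the simply connected cover at the unipotent class. Writing $E=F(\sqrt d)$, the element $d^{-1/2}\log\gamma$ is a rational regular nilpotent in $\operatorname{Lie}H_{x_2}$. So $H_{x_2}$ is quasi-split. Its Kostant section, applied to a regular element of $\operatorname{Lie}T_{\mathfrak o}$, embeds $T_{\mathfrak o}$ in $H_{x_2}$. The datum $\mathfrak o$ defines $\gamma\in T_{\mathfrak o}(E)$ inverted by Galois conjugation, and $(\gamma x_2,x_2)\in Y_{\mathfrak o}$. ∎

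### 2.3 Pre-stabilization

Let $\mathfrak o\in\mathfrak c(F_v)$ be regular, with a base point $y_0\in Y_{\mathfrak o}(F_v)$. Put $D=\prod_{\alpha\in R}(1-\alpha)$. For $\kappa\in\widehat T_{\mathfrak o}^{\,\Gamma_v}$ define
$$O^\kappa_{\mathfrak o}(\Psi)=|D(\mathfrak o)|^{1/2}\sum_{y\in G(F_v)\backslash Y_{\mathfrak o}(F_v)}\omega_v(x_2)\,\langle\kappa,\mathrm{inv}(y_0,y)\rangle\int_{G(F_v)/T_{\mathfrak o}(F_v)}\Psi(g\cdot y)\,dg.$$
For trivial $\kappa$ this is the *stable orbital integral* $SO_{\mathfrak o}(\Psi)$. Define
$$J(\Phi_1\otimes\overline{\Phi_2})=\int_{[G]}\Theta_{\Phi_1}\overline{\Theta_{\Phi_2}}.$$

**Proposition 2.2.** *Suppose that at one place each tensor in $\Psi$ is supported on regular points with anisotropic stabilizer. Then $J(\Psi)$ converges absolutely, and with rational base points*
$$J(\Psi)=\int_{A^\infty}\sum_{\mathfrak o\in\mathfrak c(F)}\ \sum_{\kappa\in\widehat T_{\mathfrak o}^{\,\Gamma}}\ \prod_vO^\kappa_{\mathfrak o}((z\Psi)_v)\,dz,$$
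*where $z$ translates the first variable.*

*Proof.* This is the argument of Langlands and Kottwitz; compare [Le]. Only finitely many rational orbits meet the support, and $z$ stays in a compact set. Each orbit contributes $\operatorname{vol}([T_{\mathfrak o}])$ times an adelic orbital integral. The factors $\omega_v$ and $|D|_v$ can be inserted by the product formula.

By Tate–Nakayama duality and (1), an adelic orbit in $Y_{\mathfrak o}(\mathbb A)$ has a rational point exactly when its invariant pairs trivially with $\widehat T_{\mathfrak o}^{\,\Gamma}$. It then contains $|\ker^1(F,T_{\mathfrak o})|$ rational orbits. Now use Fourier inversion on $\widehat T_{\mathfrak o}^{\,\Gamma}$ and Ono's formula $\operatorname{vol}([T_{\mathfrak o}])=|\widehat T_{\mathfrak o}^{\,\Gamma}|/|\ker^1(F,T_{\mathfrak o})|$. ∎

## 3. The Components of a Period

In this section and the next, fix $v\in S_0$ and drop it from the notation. We write $G,T,X$ for their $F_v$-points, and put $\delta=|2\rho|$ on $A(F)$.

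For a Borel subgroup $B'=TU'$, let $\Omega_{B'}=X\cap U'TU'^*$. This open set is isomorphic to $U'\times A(F)$ by $(u,a)\mapsto u\cdot a$. On $\Omega_{\bar B}$ the invariant measure is $\delta(a)\,du\,da$. Normalized integration over $U'$ gives
$$r_{U'}\mathcal S(\Omega_{B'})\simeq\mathcal S(A(F)),\tag{2}$$
where $T$ acts by translation through the norm.

**Lemma 3.1.** *There is $q\in\mathbb C[T]$ that annihilates $r_U\mathcal S(X\smallsetminus\Omega_B)$ and satisfies $q(w\chi)\ne0$ for all $w\in W$.*

*Proof.* There are finitely many $B$-orbits, and each contains a point $x$ normalizing $T$ [HW, §6]. Off $\Omega_B$, the image $w_x\in W$ of $x$ is non-trivial.

On the stabilizer $T_x$ we have $\delta_B^{1/2}=\delta_{B_x}$. Indeed, the roots of $U$ that the involution defining $H_x$ makes negative cancel in pairs, and the remaining root spaces form $E\otimes\operatorname{Lie}U_x$. So the orbit contributes $\mathcal S(T/T_x)$ to the Jacquet module.

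The group $T_x$ contains all $t\,w_x(\bar t)^{-1}$. Each $w\chi$ is Galois invariant and is not fixed by $w_x$, so it is non-trivial on $T_x$. Choose an element of the augmentation ideal of $\mathbb C[T_x]$ that is non-zero at every $w\chi$, and take the product over the orbits. ∎

For each $B'$, fix a non-zero functional $\lambda_{B'}$ on $I(\chi)$ that factors through the $\chi$-line of $r_{U'}I(\chi)$. Let $n:\mathcal S(X)\to I(\chi)$ be a $G$-map. By (2), the restriction of $\lambda_{B'}\circ n$ to $\Omega_{B'}$ is integration against a function
$$\sum_\xi c^{B'}_\xi(n)\,\xi,$$
where $\xi$ runs over the lifts of $\chi$. By Lemma 3.1 and the irreducibility of $I(\chi)$, these coefficients determine $n$. Put $c_\xi=c_\xi^{\bar B}$.

Globally, write a representation of type $\chi$ as $I(\chi)\otimes\Pi^{S_0}$. We define $\mathscr P_{\Pi,\xi}$ by applying $\bigotimes_{v\in S_0}c_{\xi_v}$ to $\mathscr P_\Pi$.

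The following functional equation is the source of positivity. For general linear groups it goes back to [LR, FLO].

**Proposition 3.2.** *If $B'$ and $B''$ are adjacent along the root $\alpha$, then $c^{B''}_{\xi\eta^\alpha}$ is a non-zero multiple of $c^{B'}_\xi$. In particular, $c^B_{\xi\eta^{2\rho}}$ is a non-zero multiple of $c_\xi$.*

*Proof.* Let $LV$ be the parabolic subgroup generated by $B'$ and $B''$. By regularity, both functionals factor through the irreducible direct summand $I_L(\chi)$ of $r_VI(\chi)$. Both open sets lie in $V\cdot X_L\simeq V\times X_L$, where $X_L=X\cap L$, and $r_V\mathcal S(V\cdot X_L)=\mathcal S(X_L)$. So we may assume that $G_0$ has semisimple rank one, $B'=B$ and $B''=\bar B$.

Put $p_s(u\cdot a)=\xi\delta^{(1-s)/2}(a)$ on $\Omega_B$. For large $\operatorname{Re}s$ this is a distribution on $X$. It is a product of characters of regular functions, so it continues meromorphically in $s$. At a pole at $s=0$, its leading coefficient would be equivariant and supported off $\Omega_B$, contrary to Lemma 3.1. So $p_0$ exists, and the distributions $\lambda_B\circ n$ are exactly the linear combinations of these $p_0$.

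The functional $\lambda_{\bar B}$ is obtained from $\lambda_B$ by the intertwining integral over $\bar U$, which is holomorphic at $s=0$. A calculation in $\mathrm{SL}_2$ gives a constant $e\in F^\times$ with
$$x_{-\alpha}(u)\cdot a\ \in\ U\cdot\big(\alpha^\vee(1+e\,\alpha(a)Nu)^{-1}a\big).$$
The norm pushes Haar measure on $E$ forward to a multiple of $(1+\eta(y))\,dy$. With $\zeta=(\xi\circ\alpha^\vee)^{-1}$, we therefore get, up to a constant,
$$\int_{\bar U}p_s(\bar u\cdot a)\,d\bar u=\xi\delta^{(1-s)/2}(a)\int_F(1+\eta(y))\,\big(\zeta|\cdot|^{s-1}\big)(1+e\,\alpha(a)y)\,dy.$$
Here the integral over a large ball converges for $\operatorname{Re}s>0$, the integral over its complement converges for $\operatorname{Re}s<0$, and the two are continued separately.

The term $1$ contributes the continued integral of $\zeta|\cdot|^{s-1}$ over $F$, which is zero. After rescaling $y$, the term $\eta(y)$ contributes a constant times $\eta(\alpha(a))|\alpha(a)|^{-1}$. At $s=0$ the result is thus a multiple of $\xi\eta^\alpha\delta^{-1/2}(a)$. The multiple is non-zero because the coefficients for $\bar B$ determine $n$.

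The last assertion follows by crossing each positive root once. ∎

## 4. Elliptic Test Functions

### 4.1 Elementary Functions

These are analogues of the elementary functions of Casselman and Labesse [Ca, La]. Fix a principal congruence subgroup $K=K_-K_0K_+$ of $G$ with $\chi$ trivial on $K_0$, and put $A_K=N(K_0)$.

An element of $T$ is *positive* if $|\alpha|\ge1$ on it for all $\alpha>0$, and *very positive* if all these values are sufficiently large. Negative elements are defined likewise. Write $T^+$ for the positive elements. For $a\in A(F)$ very positive or very negative respectively, put
$$\phi^\pm(a)=\delta(a)^{\mp1/2}\,\mathbf 1_{K\cdot a}.$$
For $t\in T^+$, the Hecke operator $u_t=\delta(Nt)^{1/2}e_Kte_K$ lifts the action of $t$ on $r_{\bar U}$.

**Lemma 4.1.** *Let $a_1$ be very positive and $a_2$ very negative.*

1. *We have $K\cdot a_1=K_-\cdot(A_Ka_1)$ and $u_t\phi^+(a_1)=\phi^+(N(t)a_1)$. Under (2), $\phi^+(a_1)$ maps to a fixed multiple of $\mathbf 1_{A_Ka_1}$. The opposite statements hold for $a_2$.*
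2. *We have $K\cdot a_1\times K\cdot a_2=K\cdot(A_Ka_1\times A_Ka_2)$. Let $b_1,b_2\in A(F)$ with $b_1/b_2$ positive and regular. The orbital integral of $\phi^+(a_1)\otimes\phi^-(a_2)$ at $(b_1,b_2)$, multiplied by $|D|^{1/2}$, is a fixed positive constant if $(b_1,b_2)\in T\cdot(A_Ka_1\times A_Ka_2)$, and is zero otherwise.*

*Proof.* (1) For $u\in K_+$ we have $u\cdot a_1=u(a_1u^*a_1^{-1})a_1$, and the middle factor is close to $1$ in $\bar U$. By uniqueness of the Gauss decomposition, $u\cdot a_1=\bar u\cdot(a'a_1)$ with $\bar u\in\bar U$ and $a'\in A(F)$ close to $1$. This proves the first equality. It follows that $\operatorname{vol}(K\cdot a_1)$ is proportional to $\delta(a_1)$ and that $t\cdot(K\cdot a_1)\subset K\cdot(N(t)a_1)$. The other assertions follow.

(2) For $(x_1,x_2)$ in the product, $\gamma\in Ka_1a_2^{-1}K$. Every element of this double coset is $K$-conjugate into $a_1a_2^{-1}K_0$ [Ca]. So we may assume that $\gamma=t$ is very positive. Since $tx_2\in X$, we have $x_2\bar tx_2^{-1}=t$, which forces $x_2\in T$. By (1), $x_i\in A_Ka_i$.

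Similarly, an element carrying $(b_1,b_2)$ into $A_Ka_1\times A_Ka_2$ lies in $T$. So when the orbital integral is non-zero, it equals $\delta(a_1/a_2)^{-1/2}\operatorname{vol}(KT^1/T^1)$. Finally $|D|^{1/2}=\delta(a_1/a_2)^{1/2}$ there. ∎

### 4.2 Cuspidal Functions

Let $w_0$ represent the long Weyl element. For a proper standard parabolic subgroup $P$ with unipotent radical $U_P$, put $Z_P=X\cap Pw_0$. This is closed, $P$-stable and disjoint from $\Omega_B$. Call $\Phi\in\mathcal S(X)$ *cuspidal* if all its $G$-translates map to zero in the coinvariants $\mathcal S(Z_P)_{U_P}$, for every such $P$.

Fix a set $\mathcal B$ of representatives for $A(F)/N(T)$. For $Q=\sum Q_tt\in\mathbb C[T]$, put $\phi^\pm(Q,a)=\sum Q_t\,\phi^\pm(N(t)a)$.

**Lemma 4.2.** *There are $Q^\pm\in\mathbb C[T]$, supported on very positive and very negative elements respectively, with $Q^\pm(\chi)\ne0$, such that $\phi^+(Q^+,ab)$ and $\phi^-(Q^-,b)$ are cuspidal for all $a\in\mathcal B\,N(T^+)$ and $b\in\mathcal B$. They can be chosen to work for $G$ and $G_{\mathfrak e}$ simultaneously.*

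*Proof.* The quotient $V$ of $\mathcal S(X)$ by the cuspidal functions embeds in $\bigoplus_P\mathrm{Ind}_P^G\,r_{U_P}\mathcal S(Z_P)$. By the geometric lemma and Lemma 3.1, $Q=\prod_{w\in W}w(q)$ annihilates $r_{\bar U}V$. Also $Q(\chi)\ne0$.

A $K$-fixed vector with zero image in $r_{\bar U}V$ is killed by $u_t$ for very positive $t$. By Lemma 4.1(1), a very positive translate of $Q$ therefore works for the finitely many $a,b\in\mathcal B$. Applying the $u_t$ gives all $a$. The negative case is the same. For two groups, multiply the two elements $Q$ before translating. ∎

For $\kappa\in X^*(A)/2$ and $a\in\mathcal B\,N(T^+)$, define
$$\Psi_a^\kappa=\sum_{b\in\mathcal B}\eta^{\kappa+2\rho}(b)\ \phi^+(Q^+,ab)\otimes\overline{\phi^-(Q^-,b)}.$$

**Proposition 4.3.** *The tensors in $\Psi^\kappa_a$ are supported over the classes $\mathfrak o$ of very positive elements $a'\in A(F)$. For these $T_{\mathfrak o}=T^1$, which is anisotropic. With base point $(a',1)$,*
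$$O^{\kappa'}_{\mathfrak o}(\Psi^\kappa_a)=\begin{cases}c_G\,h(a'/a)&\kappa'=\kappa,\\0&\kappa'\ne\kappa.\end{cases}$$
*Here $c_G>0$, and $h$ is supported on $N(T)$ and depends only on $Q^\pm$ and $A_K$.*

*Proof.* The orbits over $\mathfrak o$ are represented by $(a'b,b)$, where $b$ runs over $A(F)/N(T)=H^1(F,T^1)$. By Lemma 4.1(2), the normalized orbital integral at this point is a constant times $\eta^{\kappa+2\rho}(b)h(a'/a)$. Multiply by $\omega(b)\eta^{\kappa'}(b)=\eta^{2\rho+\kappa'}(b)$ and sum over $b$. ∎

## 5. The Spectral Side

We return to the global setting.

**Lemma 5.1.** *If $\Phi$ is factorizable and $\Phi_v$ is cuspidal for some $v\in S_0$, then $\Theta_\Phi$ is rapidly decreasing.*

*Proof.* We estimate $\theta(g)=\sum_x\Phi(g^{-1}\cdot x)$, which has uniform moderate growth. On a Siegel set write $g=ak$, with $k$ bounded and $a\in A(\mathbb R)^0$ embedded diagonally at infinity. Put $a^\sharp=w_0a^{-1}w_0^{-1}$. If $x=yw_0$ contributes to $\theta(g)$, then $a^{-1}ya^\sharp$ is bounded.

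Apply this element to a highest weight vector of weight $\lambda$ and take adelic heights. This gives $\lambda(a^\sharp)\ll\lambda(a)$. Replacing $\lambda$ by $-w_0\lambda$ gives the reverse inequality. So $a/a^\sharp$ is bounded, and in particular so is the central part of $a$.

Now let $\lambda$ be a multiple of the fundamental weight of a simple root $\alpha$, with maximal parabolic $P_\alpha$. If $y\notin P_\alpha$, the same argument gives $\alpha(a)\lambda(a^\sharp)\ll\lambda(a)$, so $\alpha(a)$ is bounded.

Choose $\alpha$ with $\alpha(a)$ maximal and suppose that it is large. Put $P=P_\alpha\cap P_{-w_0\alpha}$. If $\theta(g)\neq0$, then $(-w_0\alpha)(a)\asymp\alpha(a)$, and only points of $Z_P(F)$ contribute to $\theta(ug)$ for $u$ in a compact subset of $U_P(\mathbb A)$. The constant term $\theta_P(g)$ therefore unfolds to a sum of integrals over $U_P(\mathbb A)$-orbits in $Z_P(\mathbb A)$. These vanish because $\Phi_v$ is cuspidal.

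Approximation by constant terms [MW95, I.2.10], applied to the two maximal parabolics, gives $\theta(g)=\theta(g)-\theta_P(g)=O(\alpha(a)^{-m})$ for every $m$. ∎

Put $\Psi^\kappa_a=\bigotimes_{v\in S_0}\Psi^\kappa_{a_v}$. Let $\Psi$ be a test function outside $S_0$, basic outside a finite set $S$. Let $\mathcal H$ be generated by the multipliers and by the spherical Hecke algebras at the split places outside $S$. It acts on the first variable. Let $J_c(a)$ be the contribution to $J(\Psi_a^\kappa\otimes\Psi)$ of the discrete automorphic representations with $c(\Pi)=c$. This is defined by Lemma 5.1, and it is a finite sum by Harish-Chandra's finiteness theorem.

**Proposition 5.2.**

1. *The functional $\varphi\mapsto J(\varphi\star(\Psi_a^\kappa\otimes\Psi))$ on $\mathcal H$ determines every $J_c(a)$. If $\mathcal H$ acts on test functions for $X_{\mathfrak e}$ through transfer, the same procedure gives the sum of the terms mapping to $c$.*
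2. *For very positive $a$, the function $J_c(a)$ is a finite sum of characters of $\prod_{S_0}A(F_v)$ times polynomials in the valuations. The coefficient of $\xi$ is*
$$C\sum_{\substack{\Pi\text{ cuspidal of type }\chi\\c(\Pi)=c}}J_\Pi^{\xi,\,\xi\eta^\kappa}(\Psi),$$
*where $C\neq0$ is independent of $c$ and $\Psi$.*

*Proof.* (1) By Lemma 5.1, the functional is a finite sum of matrix coefficients of $L^2([G])$. On the spherical Hecke algebra it is therefore integration against a finite measure on a compact space of $*$-characters. By Stone–Weierstrass the functional determines this measure.

Satake parameters vary non-trivially and analytically in every unitary Eisenstein family. So the continuous spectrum gives no atoms, and each atom is an absolutely convergent sum over the discrete spectrum. Multipliers then separate infinitesimal characters by Arthur's argument [AC, Ch. 2, §15]. Both steps apply to $X_{\mathfrak e}$, since the transfer maps on local parameters are finite.

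(2) It suffices to treat one place of $S_0$ at a time. Projection to a discrete $\Pi$ commutes with $u_t$. For very positive $t$, Casselman's formula reads
$$\langle u_te,e'\rangle=\langle r_{\bar U}(t)e_{\bar U},e'_U\rangle ,$$
with the canonical pairing of Jacquet modules on the right. By Lemma 4.1(1), the contribution of $\Pi$ has the stated form, and each character occurring lifts an exponent of $\Pi_v$. So $\xi_v$ occurs only if $\Pi_v\simeq I(\chi_v)$. In that case $\Pi$ is tempered at $v$, hence cuspidal [Cl, Proposition 4.10].

For $I(\chi_v)$ the canonical pairing pairs the two $w\chi_v$-lines non-degenerately. Let $n_1,n_2:\mathcal S(X(F_v))\to I(\chi_v)$ be $G(F_v)$-maps. By Lemma 4.1(1), the $\chi_v$-line contributes to their pairing on $\Psi_a^\kappa$ a fixed non-zero multiple of
$$Q^+(\chi)\overline{Q^-(\chi)}\sum_{\xi_1,\xi_2}c_{\xi_1}(n_1)\,\overline{c^B_{\xi_2}(n_2)}\sum_{b\in\mathcal B}\eta^{\kappa+2\rho}(b)\,\xi_1(ab)\,\overline{\xi_2(b)}.$$
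The inner sum vanishes unless $\xi_2=\xi_1\eta^{\kappa+2\rho}$. By Proposition 3.2, the coefficient of $\xi(a)$ is a non-zero multiple of $c_\xi(n_1)\overline{c_{\xi\eta^\kappa}(n_2)}$. ∎

### 5.1 Proof of Theorem A

Suppose the stable orbital integrals of $\Psi_S$ vanish. This property is preserved by central translations, and by multipliers at split archimedean places [MW16, Ch. IV]. Apply Proposition 2.2 to $\varphi\star(\Psi^0_a\otimes\Psi)$. The terms with non-trivial $\kappa$ vanish at $S_0$ by Proposition 4.3, and the other terms vanish at $S$.

Proposition 5.2 now gives $\sum_{c(\Pi)=c}J_\Pi^{\xi,\xi}(\Psi_S\otimes\Psi^S)=0$ for every $c$ and every $\Psi^S$. Let the Hecke algebra of fixed level outside $S\cup S_0$ act on $\Psi^S$. Matrix coefficients of inequivalent irreducible modules are linearly independent, so the part of the sum with $\Pi^{S\cup S_0}\simeq\tau$ vanishes. ∎

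### 5.2 Proof of Corollary A

It suffices to change one place $w$. Choose $\xi$, and a factorizable $\Phi$ supported on the orbit of $x$, with $\mathscr P_{\Pi,\xi}(\Phi)\ne0$. Apply Theorem A with $S=\{w\}$ and $\Psi^S=\Phi^w\otimes\overline{\Phi^w}$. It gives a stable distribution $\sum p(\sigma)\operatorname{tr}\sigma$ with $p\ge0$ and $p(\sigma_w)>0$.

By [A13, Theorem 1.5.2], all $\sigma$ that occur lie in the packet of $\sigma_w$. By the endoscopic character identities [A13, Theorem 2.2.1], a stable combination of these characters is a multiple of their sum. So $p$ is positive on the whole packet.

The modified representation is therefore cuspidal, and is distinguished by some $H_{x'}$ with $x'$ in the orbit of $x$ outside $S_0$. We may take $S_0$ to be one place $v$. Since $v$ is finite and non-split, $H^1(F_v,H)$ is dual to $\pi_0(Z(\widehat H)^\Gamma)$. Reciprocity [K86, §2] then puts $x'$ in the orbit of $x$ at $v$ as well. By (1), they lie in the same rational orbit. ∎

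# Part 2. The Endoscopic Terms

From now on assume $(\star)$. Since $\widehat G_0$ has simply connected derived group, the centralizer of $\kappa$ is connected and its Weyl group is $W_{\mathfrak e}=\mathrm{Stab}_W(\kappa)$. We give $G_{0,\mathfrak e}$ the torus $A$ and the induced positive roots.

## 6. Matching

A rational point $\mathfrak o'$ of $\mathfrak c_{\mathfrak e}=A/W_{\mathfrak e}$ with regular image $\mathfrak o$ is the same as the point $\mathfrak o$ together with a Galois fixed element of $\widehat T_{\mathfrak o}$ in the Weyl orbit of $\kappa$. We again write $\kappa$ for that element. We say $\Psi_v$ and $\Psi_{\mathfrak e,v}$ *match* if
$$O^\kappa_{\mathfrak o}(\Psi_v)=SO_{\mathfrak o'}(\Psi_{\mathfrak e,v})$$
for all such $\mathfrak o'\in\mathfrak c_{\mathfrak e}(F_v)$. The base point is $y_0(\mathfrak o)$ from Lemma 2.1.

Let $\Delta_0$ be the Langlands–Shelstad factor [LS] for our pinning and the inclusion of dual groups, with the discriminant term removed. We use the following results of ordinary endoscopy.

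- **(E1)** The factor $\Delta_0$ is $1$ on the split torus and satisfies the product formula. Every test function has a transfer. At finite places, spherical functions transfer by restriction of Satake transforms [W97, W06, Ha, N].
- **(E2)** For an unramified group and large residue characteristic, the fundamental lemma for Lie algebras holds for unramified endoscopic groups, with a Kostant section as base point [N, W06]. For a ramified endoscopic group, the $\kappa$-orbital integrals of the unit function on the group vanish [K86, Proposition 7.5].
- **(E3)** On $p$-adic Lie algebras, $\Delta_0$ is $1$ on a Kostant section [K99]. Matching is compatible with $\exp$ near zero, and is preserved by Fourier transform up to a non-zero constant [W97].
- **(E4)** At archimedean places, transfer can be taken to preserve $K_\infty$-finiteness, and it commutes with multipliers. Stability of a virtual character can be tested on $K_\infty$-finite functions, and the transfer of a stable virtual character is a virtual character (Shelstad, Clozel–Delorme; see [MW16, Ch. IV]).

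### 6.1 Unramified Places

**Proposition 6.1.** *The basic functions match at every place $v\notin S_{\rm bad}$ that is unramified in $E$.*

*Proof.* We descend by the topological Jordan decomposition, as Hales and Waldspurger do for groups. Choose $S_{\rm bad}$ so that outside it (E2) applies, $y_0$ is integral with $\gamma$ of regular reduction, and $\exp$ identifies topologically nilpotent and topologically unipotent elements. Write $\mathcal O=\mathcal O_v$ and $E_v=F_v[\sqrt d]$ with $d$ a unit; the split algebra is allowed. We may assume that $\mathfrak o'$ is integral, since otherwise both sides vanish.

*Step 1: Descent.* Let $y\in Y_{\mathfrak o}(\mathcal O)$. Write $\gamma=s\exp(\sqrt dZ)$, with $s$ of finite order prime to $p$. The centralizer of $s$ in $H_{x_2}$ is a smooth $\mathcal O$-group. Its identity component $H_s$ is reductive, its component group is finite étale, and $Z\in\mathfrak h_s(\mathcal O)$.

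We claim that $Z_1\mapsto s\exp(\sqrt dZ_1)$ identifies the $H_s(\mathcal O)$-orbits of integral stable conjugates of $Z$ with the $G(\mathcal O)$-orbits in $Y_{\mathfrak o}(\mathcal O)$, preserving stabilizers.

By Lang's theorem $G(\mathcal O)$ is transitive on $X(\mathcal O)$, so we may fix $x_2$. Let $\gamma_1$ be another integral point over $\mathfrak o$, with finite order part $s_1$. An element of $H_{x_2}(\overline{F}_v)$ carrying $\gamma$ to $\gamma_1$ is unique modulo $T_{\mathfrak o}\subset H_s$. It therefore selects a rational component of the transporter from $s$ to $s_1$. This component extends to an $H_s$-torsor over $\mathcal O$, which is trivial by Lang's theorem. So we can arrange that $s_1=s$ and that the conjugating element lies in $H_s$. The same uniqueness shows that an element of $H_{x_2}(\mathcal O)$ conjugating two such points lies in $H_s(\mathcal O)$. This proves the claim.

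The discriminants have the same absolute value, and $\omega_v=1$ on $X(\mathcal O)$. So the $\kappa$-orbital integral of the basic function, based at $y$, equals that of $\mathbf 1_{\mathfrak h_s(\mathcal O)}$, based at $Z$. This step applies equally to $X_{\mathfrak e}$.

*Step 2: Comparison.* Take $y=y_0(\mathfrak o)$. Then $Z$ has regular nilpotent reduction, so it lies on the Kostant section of an integral pinning of $H_s$. The pair $(T_{\mathfrak o},\kappa)$ defines an endoscopic group $M$ of $H_s$. Its roots are the roots of $G_{0,\mathfrak e}$ that are trivial on $s$.

Suppose the fiber of $X_{\mathfrak e}\times X_{\mathfrak e}$ over $\mathfrak o'$ has an integral point. The connected centralizer attached to it in Step 1 is unramified, contains $T_{\mathfrak o}$ and has the roots of $M$. So it is $M$, and the required identity is the fundamental lemma in (E2).

Such a point exists whenever $M$ is unramified. Indeed, an unramified maximal torus of $M$ is a twist of $T^1$ by an unramified $W_{\mathfrak e}$-cocycle, so it embeds over $\mathcal O$ in the stabilizer of $1\in X_{\mathfrak e}$. The element $s$ is fixed by the Weyl group of $M$, so it gives a point $s_{\mathfrak e}\in X_{\mathfrak e}(\mathcal O)$ with connected centralizer $M$. Take $s_{\mathfrak e}\exp(\sqrt dZ_{\mathfrak e})$, where $Z_{\mathfrak e}$ is the point of a Kostant section of $M$ corresponding to $Z$.

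In the remaining case $M$ is ramified and the stable side is zero. The $\kappa$-side vanishes by (E2), applied at $\exp Z$. ∎

### 6.2 Split Places

At a split place our matching uses the transfer factor $\Delta=\langle\kappa,\mathrm{inv}(y_0(\mathfrak o),y)\rangle$. It is defined over any local field $k$ of characteristic zero.

**Proposition 6.2.** *We have $\Delta=\Delta_0$.*

*Proof.* The two factors transform in the same way under stable conjugation. So their ratio $r_k$ is a locally constant function on the strongly $G_0$-regular set of $G_{0,\mathfrak e}(k)$. It is $1$ on $A(k)$, and hence identically $1$ for $k=\mathbb C$.

Over any number field $L$, the ratios satisfy the product formula. For almost all $w$, the ratio is $1$ on $G_{0,\mathfrak e}(\mathcal O_w)$. Indeed, both factors satisfy the fundamental lemma, by (E1) and Proposition 6.1, and the stable orbital integral is positive there.

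Let $k$ be $p$-adic, and write $k=L_u$ with $L$ totally imaginary. Let $G_{\rm sc}$ be the simply connected cover of the derived group of $G_{0,\mathfrak e}$. A given element of $G_{0,\mathfrak e}(k)=A(k)G_{\rm sc}(k)$ can be approximated by $tg$, with $t\in A(L)$ and $g\in G_{\rm sc}(k)$. By strong approximation, choose $g'\in G_{\rm sc}(L)$ such that:

- $g'$ is close to $g$ at $u$;
- $tg'$ is close to a regular element of $A(L_w)$ at the other finite places that are bad or where $t$ is not integral;
- $g'$ is integral at all remaining finite places.

All ratios at $tg'$ away from $u$ are $1$, so $r_k=1$. Finally, the product formula over $\mathbb Q$ gives $r_{\mathbb R}=1$ on a dense set. ∎

### 6.3 The Places of $S_0$

Use the same $K_0$, $\mathcal B$ and $Q^\pm$ for both groups.

**Proposition 6.3.** *There is $\mu\in X^*(A)$ such that, for $v\in S_0$ and very positive $a$, the function $\Psi^\kappa_a$ matches $C_v\,\eta^\mu(a)\,\Psi^0_{\mathfrak e,a}$, with $C_v\ne0$ independent of $a$.*

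*Proof.* On the regular locus $A^{\rm reg}$, the elements of $G$ carrying $y_0(a')$ to $(a',1)$ form a $T^1$-torsor. Since $\mathrm{Pic}(A^{\rm reg}_E)=0$, the sequence $1\to T^1\to T\to A\to1$ shows that this torsor comes from a morphism $\beta:A^{\rm reg}\to A$.

The function $\kappa\circ\beta$ is a unit on $A^{\rm reg}$. The roots are primitive in $X^*(A)$, so this unit has the form $e\,\mu\prod_{\alpha>0}(1-\alpha^{-1})^{m_\alpha}$, with $e\in F^\times$ and $\mu\in X^*(A)$. For very positive $a'$ the factors $1-\alpha(a')^{-1}$ are squares. Changing the base point from $(a',1)$ to $y_0(a')$ therefore multiplies $O^\kappa$ by $\eta(e)\eta^\mu(a')$. On the support of $h(a'/a)$ we have $\eta^\mu(a')=\eta^\mu(a)$.

The points of $\mathfrak c_{\mathfrak e}$ above the class of $a'$ are the classes of $wa'$, for $w\in W_{\mathfrak e}\backslash W$. They correspond to the characters $w^{-1}\kappa$. For $w\notin W_{\mathfrak e}$, both sides vanish by Proposition 4.3. For $w\in W_{\mathfrak e}$, the same proposition gives the claim. ∎

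## 7. Proof of Theorem B

Let $\varphi\in\mathcal H$, with transfer $\varphi_{\mathfrak e}$. Expand $J(\varphi\star(\Psi^\kappa_a\otimes\Psi))$ by Proposition 2.2. By Proposition 4.3, only characters in the Weyl orbit of $\kappa$ contribute. The expansion is thus a sum over the points $\mathfrak o'\in\mathfrak c_{\mathfrak e}(F)$ with regular image.

Expand $J_{\mathfrak e}(\varphi_{\mathfrak e}\star(\Psi^0_{\mathfrak e,a}\otimes\Psi_{\mathfrak e}))$ in the same way. Only stable terms contribute. They are indexed by the same $\mathfrak o'$, by Lemma 2.1(2) and the support at $S_0$.

The two groups have the same $A^\infty$, and translation by it preserves matching. Propositions 6.1–6.3, together with (E1) and (E4), identify the terms place by place. Hence
$$J(\varphi\star(\Psi^\kappa_a\otimes\Psi))=\Big(\prod_{v\in S_0}C_v\,\eta^\mu(a_v)\Big)\,J_{\mathfrak e}(\varphi_{\mathfrak e}\star(\Psi^0_{\mathfrak e,a}\otimes\Psi_{\mathfrak e})).$$
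Proposition 5.2(1) gives the same identity for the parts belonging to $c$. Take the coefficient of $\xi\eta^\mu$ on both sides, using Proposition 5.2(2). ∎

# Part 3. Functoriality

## 8. Proof of Theorem C

We must find matching functions on which the right side of Theorem B does not cancel. At finite places we use the link between genericity and the Kostant section; compare [V17].

**Lemma 8.1.** *Let $k$ be $p$-adic and $\sigma_0$ an irreducible generic representation of $G_{0,\mathfrak e}(k)$. There are matching functions $f,f_{\mathfrak e}$ such that $\operatorname{tr}\sigma_0(f_{\mathfrak e})>0$, and $\operatorname{tr}\sigma(f_{\mathfrak e})\ge0$ for all irreducible unitary $\sigma$.*

*Proof.* Choose $\phi\ge0$ in $\mathcal S(\mathfrak g_0(k))$, supported in the open set of conjugates of the Kostant section in (E3), and positive at its nilpotent point. The Chevalley map is submersive on regular elements. So the normalized $\kappa$-orbital integrals of $\phi$ are given by its push-forward, which is non-negative, locally constant, compactly supported and positive at $0$. Let $h$ be the pull-back of this function to the Chevalley base of $\mathfrak g_{0,\mathfrak e}$.

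Choose $\phi_1\ge0$ supported on regular elements of $\mathfrak g_{0,\mathfrak e}(k)$, non-zero on every regular nilpotent orbit, and with push-forward $h_1$ positive on $\operatorname{supp}h$. Then $\phi_{\mathfrak e}=\phi_1h/h_1$ is non-negative and matches a multiple of $\phi$.

Let $f$ and $f_{\mathfrak e}$ be the Fourier transforms of $\phi(\varpi^{2m}\cdot)$ and $\phi_{\mathfrak e}(\varpi^{2m}\cdot)$, transported by $\exp$. For large $m$ they match after rescaling $f$, by (E3).

For a fixed lattice $\Lambda$, the function $f_{\mathfrak e}$ is supported on the group $\exp(\varpi^{2m}\Lambda)$. There it is a non-negative combination of the functions $\psi(\langle Z,\log\cdot\rangle)$ with $Z\in\varpi^{-2m}\operatorname{supp}\phi_{\mathfrak e}$, where $\psi$ is the additive character. For large $m$ these functions are characters, since commutators have size $\varpi^{4m}$. So $f_{\mathfrak e}$ acts by a positive semi-definite operator in every unitary representation.

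By the local character expansion, $\operatorname{tr}\sigma_0(f_{\mathfrak e})$ is a positive multiple of
$$\sum_{O}c_O(\sigma_0)\,|\varpi|^{-m\dim O}\int_{-O}\phi_{\mathfrak e},$$
where $O$ runs over the nilpotent orbits. For regular $O$, the coefficient $c_O(\sigma_0)$ is the dimension of a space of Whittaker functionals [MW87, V14]. These terms dominate for large $m$, and their sum is positive. ∎

*Proof of Theorem C.* Let $S$ contain the archimedean places and the split places where $\Pi_{\mathfrak e}$ ramifies. Let $c$ be the image of $c(\Pi_{\mathfrak e})$. Choose $\xi$ such that $\mathscr P_{\Pi_{\mathfrak e},\xi}$ is non-zero on a function basic outside $S$. At the finite places of $S$, use Lemma 8.1.

Each term on the right side of Theorem B is a non-negative number times $\prod_{v\in S}\operatorname{tr}\sigma_v(f_{\mathfrak e,v})$. As a distribution in the archimedean function, the sum is therefore a finite combination
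$$\Theta_{\mathfrak e}=\sum_\sigma p(\sigma)\Theta_\sigma$$
of characters, with $p\ge0$ and $p(\sigma)>0$ for some generic $\sigma$. It is stable by Theorem A. By (E4) and (E1), its transfer is a virtual character $\Theta$ that satisfies
$$|D(t)|^{1/2}\Theta(t)=\sum_{w\in W_{\mathfrak e}\backslash W}|D_{\mathfrak e}(wt)|^{1/2}\,\Theta_{\mathfrak e}(wt)$$
on the split torus, with one such sum for each archimedean place.

As $t\to1$, the function $|D_{\mathfrak e}|^{1/2}\Theta_\sigma$ has a non-negative limit, which is positive exactly when $\sigma$ is generic [BP, Propositions 4.5.1 and 4.8.1]. Hence $\Theta\ne0$. The left side of Theorem B is then non-zero for some $\Psi$. This gives a distinguished cuspidal $\Pi$ of type $\chi$ with $c(\Pi)=c$.

For assertion (2), add to $S_0$ any finite set $\Sigma$ of the inert places in question, and repeat the argument with the same functions at the finite places of $S$. The resulting representation has the required component at each place of $\Sigma$, and this component is unramified. Its level and infinitesimal character are therefore independent of $\Sigma$. There are only finitely many such cuspidal representations, so one of them works for every $\Sigma$. ∎

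## 9. Exceptional Groups

We prove Corollary C. Take
$$G_0=(\mathbb G_m\times E_7^{\rm sc})/\mu_2,\qquad(\mathbb G_m\times E_6^{\rm sc})/\mu_3,\qquad G_2 .$$
Choose $\kappa$ whose centralizer in the derived group of $\widehat G_0$ is respectively
$$\mathrm{SL}_8/\mu_2,\qquad(\mathrm{SL}_2\times\mathrm{SL}_6)/\mu_2,\qquad(\mathrm{SL}_2\times\mathrm{SL}_2)/\mu_2.$$
After multiplication by a central element, $\kappa$ has order two. The adjoint group of $G_{0,\mathfrak e}$ is $G_1=\prod\mathrm{PGL}_{n_i}$, and the map $G_{0,\mathfrak e}\to G_1$ defines the pull-back in the statement. In each case $(2\rho_{\mathfrak e})(-1)$ is the class of the diagonal $-1$, which is trivial. Thus $\rho_{\mathfrak e}\in X^*(A)$.

*Step 1: Unitary periods.* Regularity at $S_0$ implies $\pi_i\not\simeq\pi_i\otimes\eta$, so $\pi_E$ is cuspidal [AC]. Let $x$ be the point of Lemma 2.1(2) for $\prod\mathrm{SL}_{n_i}$. Write $\mathrm{SU}$, $\mathrm U$, $\mathrm{PU}$ and $H_{\mathfrak e}$ for its quasi-split stabilizers in the groups attached to $\prod\mathrm{SL}_{n_i}$, $\prod\mathrm{GL}_{n_i}$, $G_1$ and $G_{0,\mathfrak e}$.

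The period $P_{\mathrm U}$ is non-zero on $\pi_E$ [Ja]. It is a product of equivariant local functionals $\alpha_x$, which are non-zero on spherical vectors for unramified data [FLO]. After enlarging $S_{\rm bad}$, we get $\varphi\in\pi_E$ with $P_{\mathrm U}(\varphi)\ne0$ that is spherical at the non-split places outside $S_0$.

The functionals $\alpha_x$ are defined by a transfer with factor $\eta(a_1)\eta(a_2)^2\cdots\eta(a_n)^n$. Since $\pi$ has trivial central character, this gives $\alpha_{\lambda x}=\eta(\lambda)^{n(n+1)/2}\alpha_x$. All $n_i$ are even, so for $h\in\mathrm{PU}(\mathbb A)$ with similitude factors $\lambda_i$,
$$P_{\mathrm U}(h\varphi)=\nu(h)P_{\mathrm U}(\varphi),\qquad\nu(h)=\prod_i\eta(\lambda_i)^{n_i/2}.$$

The character $\nu$ is trivial on $H_{\mathfrak e}(\mathbb A)$. To see this, let $G^\sharp=G_{0,\mathfrak e}\times_{G_1}\prod\mathrm{GL}_{n_i}$. The weight $\epsilon=(n_i-1,\dots,1,0)_i-\rho_{\mathfrak e}$ is a character of $G^\sharp$. Lift $h\in H_{\mathfrak e}(\mathbb A)$ to $g\in G^\sharp(\mathbb A_E)$, so that $g\cdot x=\lambda x$. Applying $\epsilon$ gives $\prod\lambda_i^{n_i(n_i-1)/2}=N\epsilon(g)$, and hence $\nu(h)=1$.

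*Step 2: The period over $H_{\mathfrak e}$.* The function $\ell(h)=\int_{[\mathrm{SU}]}\varphi(uh)\,du$ is continuous on the compact abelian group
$$\mathcal C=\mathrm{PU}(\mathbb A)\big/\overline{\mathrm{PU}(F)\,\mathrm{SU}(\mathbb A)}.$$
Let $\mathcal C_{\mathrm U}$ and $\mathcal C_{\mathfrak e}$ be the closures of the images of $\mathrm U(\mathbb A)$ and $H_{\mathfrak e}(\mathbb A)$. Up to constants, the two periods of $h\varphi$ are the averages of $\ell$ over $\mathcal C_{\mathrm U}h$ and $\mathcal C_{\mathfrak e}h$.

By Step 1, the average of $\ell$ over $\mathcal C_{\mathrm U}\mathcal C_{\mathfrak e}$ is non-zero. Elements supported at split places are dense in $\mathcal C_{\mathrm U}$, because an automorphic character of $\mathrm U(1)$ trivial at all split places is trivial. So the $H_{\mathfrak e}$-period of $h\varphi$ is non-zero for some such $h$.

*Step 3: Conclusion.* Pull $h\varphi$ back to $G_{\mathfrak e}(\mathbb A)$. It lies in a finite sum of cuspidal representations, all locally generic and of type $\chi$, and it is spherical at the non-split places outside $S_0$. By Step 2, one summand satisfies the hypotheses of Theorem C.

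The central character of its transfer $\Pi$ is trivial at almost all split places, hence trivial. The center of $G_0$ is a split torus, so $\Pi$ descends to a cuspidal representation of $G_{\rm ad}(\mathbb A_E)$. ∎
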